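\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathbb D}
\newcommand{\m}{\mathfrak m}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\eps}{\varepsilon}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}

\title{Wasserstein spaces carry a Brownian motion in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On the Wasserstein space over any closed connected Riemannian manifold, we construct a reference probability measure. It has full support, is concentrated on positive densities of prescribed regularity, is quasi-invariant under diffeomorphisms isotopic to the identity, and has an integration by parts formula. The Otto gradient then defines a diffusion with a logarithmic Sobolev inequality and a bounded heat kernel. Its intrinsic distance is exactly $W_2$, so Varadhan's formula holds with the Wasserstein distance. To our knowledge, a diffusion with this last property was known only in dimension one.
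\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{General introduction}
Otto's calculus treats the space $\PP$ of probability measures on a manifold $M$ as an infinite dimensional Riemannian manifold, with distance $W_2$. It provides gradients and geodesics but no volume, and therefore no Laplacian and no Brownian motion. Any probability measure $\m$ on $\PP$ defines an energy
$$
\EE(F)=\int_\PP\int_M|\nabla F(\mu)(x)|^2\,\mu(dx)\,\m(d\mu).
$$
The problem is to choose $\m$ so that $\EE$ generates a diffusion which sees the whole geometry. Its noise should act in every tangent direction, and its behavior in small time should recover $W_2$.

We solve this problem for every closed connected Riemannian manifold. Given an integer $\ell\ge1$, we construct a measure $\m$ with the following properties.
\begin{enumerate}
\item It has full support, and $\m$-almost every $\mu$ has a positive $C^\ell$ density (Theorem \ref{thm:measure}).
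\item It has an integration by parts formula along every smooth vector field, and it is quasi-invariant under every smooth diffeomorphism isotopic to the identity (Theorems \ref{thm:ibp} and \ref{thm:qi}).
\item The energy $\EE$ is closable and generates a reversible diffusion on $\PP$, driven by the Dean--Kawasaki noise (Theorem \ref{thm:form}).
\item A logarithmic Sobolev inequality holds, and the semigroup $P_t$ has a bounded kernel (Theorem \ref{thm:lsi}).
\item The Sobolev functions whose gradient is bounded by $1$ are exactly the $1$-Lipschitz functions for $W_2$. For non-empty open sets $A,B\subset\PP$,
$$
\lim_{t\to0}4t\log\int_AP_t\mathbf 1_B\,d\m=-\inf_{\mu\in A,\ \nu\in B}W_2^2(\mu,\nu)
$$
(Theorems \ref{thm:stol} and \ref{thm:varadhan}).
\end{enumerate}

The measure $\m$ is the law of the image of the volume by an infinite composition $\varphi_1\circ\varphi_2\circ\cdots$ of independent random diffeomorphisms. The map $\varphi_k$ is typically extremely close to the identity, but it contains \emph{all} frequencies up to a large cutoff. This redundancy is used twice. A diffeomorphism acting on the left can be absorbed, one factor after another, by shifts which depend only on the previous factors; this gives (2). Late factors can also undo any motion of the early ones, so that paths of measures can be followed at almost no extra cost; this gives (5).

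\subsection*{Motivations}
Bertucci \cite{Ber} names the construction of a reference measure as one of the questions behind his study of the Radon--Nikodym property of Wasserstein spaces, and suggests looking for it as the long time limit of a measure-valued process. Our measure is such a limit, although the proofs do not use the results of \cite{Ber}.

In dimension one, the model is the entropic measure of von Renesse and Sturm \cite{vRS}. They proved quasi-invariance, integration by parts and closability, and identified the intrinsic distance with $W_2$. The logarithmic Sobolev inequality is due to D\"oring and Stannat \cite{DoS}. Another process with Wasserstein asymptotics was built by Konarovskyi and von Renesse \cite{KR}. These works use the isometry between measures and quantile functions, which has no analogue in higher dimension.

In higher dimension, several parts of the picture were known separately. Dello Schiavo \cite{DS2,DS3} constructed diffusions on purely atomic measures. They conserve the masses of the atoms, so that the Dirichlet--Ferguson diffusion is not ergodic and its intrinsic distance is not $W_2$. Sturm \cite{Stu} constructed a diffusion reversible for the entropic measure by relaxing the energy, and proved that it is non-degenerate on spheres and tori. Ren and Wang \cite{RW} obtained a logarithmic Sobolev inequality and a discrete spectrum for images of Gaussian measures; see \cite{PS} for a related class of measures. Lipschitz functions belong to the Sobolev space in great generality \cite{DS1,FSS}, which is one half of (5). Finally, Shavgulidze \cite{Sha} constructed quasi-invariant measures on groups of diffeomorphisms, and these can be pushed to $\PP$. Quasi-invariance alone is therefore not new. What is new, as far as we know, is the other half of (5) in dimension at least two, and the existence of a single measure with all five properties.

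\subsection*{Organization of the manuscript}
The preliminaries fix notation and state the classical results we use. Part 1 constructs $\m$ and proves (1) and (2). Part 2 studies the diffusion, proves (3)--(5), and ends with extensions and open questions. The known half of (5) is proved in the appendix.

\section*{Preliminaries}

\subsection*{Wasserstein spaces}
Throughout, $M$ is a closed connected Riemannian manifold and $\lambda$ is its normalized volume. Densities are taken with respect to $\lambda$. The space $(\PP,W_2)$ of probability measures on $M$ is compact. We write $\langle f,\mu\rangle=\int f\,d\mu$. For vector fields, $\langle\cdot,\cdot\rangle_\mu$ and $\|\cdot\|_\mu$ are the scalar product and the norm of $L^2(\mu)$. A \emph{cylinder function} and its gradient are
$$
F(\mu)=\Phi(\langle f_1,\mu\rangle,\dots,\langle f_p,\mu\rangle),\qquad \nabla F(\mu)=\sum_i\partial_i\Phi\,\nabla f_i,
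$$
with $\Phi$ and the $f_i$ smooth.

\subsection*{Classical results}
\begin{enumerate}
\item[(A)] (Moser \cite{Mos}.) Let $\rho_0,\rho_1$ be smooth positive probability densities and let $\Delta p=\rho_0-\rho_1$. The flow $(H^\tau)_{\tau\in[0,1]}$ of $\nabla p/((1-\tau)\rho_0+\tau\rho_1)$ satisfies $H^1_\#\rho_0=\rho_1$. It depends smoothly on parameters, and it is the identity if $\rho_0=\rho_1$.
\item[(B)] (Otto and Westdickenberg \cite{OW}.) For such densities, $W_2(\rho_0,\rho_1)$ is the infimum of $\int_0^1\|w^t\|_{\nu^t}dt$ over the smooth solutions of $\partial_t\nu+\mathrm{div}(\nu w)=0$ with $\nu>0$, $\nu^0=\rho_0$ and $\nu^1=\rho_1$.
\item[(C)] (Bakry--\'Emery and HWI inequalities \cite{OV,Cor}.) Consider a probability density $e^{-U}$ on a Euclidean space, where $U-|x|^2/(2a^2)$ is convex with values in $(-\infty,\infty]$. Then $\Ent(f^2)\le2a^2\int|\nabla f|^2$. If the support has diameter at most $1$, then also $\Ent(f^2)\le\tau\int|\nabla f|^2+\tau^{-1}\int f^2$ for all $\tau>0$.
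\item[(D)] (Girsanov.) Let $(\xi_k)$ be independent centered Gaussian vectors with covariances $a_k^2\mathrm{Id}$, and let $h_k$ be a measurable function of $\xi_1,\dots,\xi_{k-1}$. If $\sum a_k^{-2}|h_k|^2$ is bounded by a constant, the law of $(\xi_k+h_k)$ is absolutely continuous with respect to that of $(\xi_k)$.
\end{enumerate}

\subsection*{Scales}
Embed $M$ isometrically in some $\R^n$. Let $R$ be the nearest point retraction onto $M$, defined with bounded derivatives on a tubular neighborhood $\mathcal U$. We regard a large cube containing $\mathcal U$ as a torus $\mathbb T$, with its Haar probability measure. Fix $\ell\ge1$ and set
$$
s=\ell+n+3,\qquad N_k=2^{k^3},\qquad q_k=N_{k-1}/N_k.
$$
Unless indicated otherwise, constants $C$ depend only on the embedded manifold and on $\ell$. Since $2^{-3k^2}\le q_k\le2^{-k^2}$, for every $C>0$ we have
\begin{equation}\label{eq:scales}
C^kq_k\to0,\qquad \sum_{k\ge1}C^kq_k^{-C}N_{k-1}^{-1}<\infty.
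\end{equation}

For a vector or matrix valued map $u$ on $M$, let $|u|_j$ be its $C^j$ norm in a fixed finite atlas. Set
$$
[u]_k=\sum_{j=1}^{s+1}N_k^{1-j}|u|_j,\qquad \|u\|_k=N_k|u|_0+[u]_k.
$$
Note that $[u]_k\le[u]_{k-1}$. We call a map $A$ \emph{$k$-bounded} if $|A|_j\le CN_k^j$ for $0\le j\le s+1$. Every $u$ is $k$-bounded with constant $[u]_k$. The chain rule and the Leibniz rule give the following.
\begin{enumerate}
\item[(R1)] If $\Phi:M\to M$ has $[\Phi]_k\le C$, then $[u\circ\Phi]_k\le C'[u]_k$.
\item[(R2)] If $A$ is $k$-bounded, then $\|Au\|_k\le C'\|u\|_k$.
\item[(R3)] If $\Phi:M\to\mathcal U$ has $[\Phi]_k\le C$, and the derivatives of order $j\le s+1$ of a map $G$ on $\mathcal U$ are bounded by $CN_k^j$, then $G\circ\Phi$ is $k$-bounded.
\end{enumerate}

Let $V_k$ be the space of $\R^n$-valued trigonometric polynomials on $\mathbb T$ of degree at most $N_k$ in each variable, with the Euclidean structure of $L^2(\mathbb T)$. Norms of its elements written $\|\cdot\|_\infty$ or $\|\cdot\|_{C^1}$ are taken on $\mathbb T$. For $\xi\in V_k$, the inequalities of Cauchy--Schwarz and Bernstein give
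\begin{equation}\label{eq:bern}
\|\xi\|_\infty\le(2N_k+1)^{n/2}\|\xi\|_{L^2},\qquad \|D\xi\|_\infty\le CN_k\|\xi\|_\infty.
\end{equation}
For $u:M\to\R^n$, extend $u$ to $\mathbb T$ as $u\circ R$ times a fixed cutoff function, and apply a smooth Fourier truncation at frequency $N_k$. The result $\Pi_ku\in V_k$ satisfies
\begin{equation}\label{eq:jackson}
\|\Pi_ku\|_\infty\le C|u|_0,\quad \|\Pi_ku\|_{C^1}\le C|u|_1,\quad |u-\Pi_ku|_j\le CN_k^{j-s-1}|u|_{s+1}\quad(j\le s+1).
\end{equation}

\part{The reference measure}

\section{Construction}

For $\xi:\mathbb T\to\R^n$ small in $C^1$, set $\varphi_\xi(x)=R(x+\xi(x))$ for $x\in M$. Fix $c\in(0,\frac12)$ so small that, whenever $\|\xi\|_{C^1}<c$, the map $\varphi_\xi$ is a diffeomorphism of $M$ with
$$
\|DR(x+\xi(x))\|\le2,\qquad \|D\varphi_\xi^{\pm1}\|\le1+C\|\xi\|_{C^1}\le2.
$$
Let $B_k=\{\xi\in V_k:\|\xi\|_{C^1}<c\}$. This set is convex and has diameter at most $1$ in $L^2$.

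Let $\gamma_k^0$ be the centered Gaussian measure on $V_k$ with covariance $N_k^{-2s}\mathrm{Id}$. Define probability measures
$$
\gamma_k=Z_k^{-1}\big(1-\|\xi\|_{C^1}/c\big)_+^2\,\gamma_k^0,\qquad \gamma=\bigotimes_{k\ge1}\gamma_k,\qquad \gamma^0=\bigotimes_{k\ge1}\gamma_k^0.
$$
By \eqref{eq:bern}, $\int\|\xi\|_\infty^2d\gamma_k^0\le CN_k^{2n-2s}$. Hence $\sum(1-Z_k)<\infty$ and $\prod Z_k>0$. Writing $\E$ for the expectation under $\gamma$, we obtain
\begin{equation}\label{eq:moment}
\E\|\xi_k\|_\infty^2\le CN_k^{-2\ell-6}.
\end{equation}
Thus $\gamma$ is concentrated on
$$
\Xi=\Big\{\xi=(\xi_k)_{k\ge1}:\ \xi_k\in B_k\text{ for all }k,\ \ \sum_kN_k^{\ell+2}\|\xi_k\|_\infty<\infty\Big\}.
$$
Its density with respect to $\gamma^0$ is positive on $\Xi$, so the two measures are equivalent there. For $\xi\in\Xi$ we write
$$
\varphi_k=\varphi_{\xi_k},\qquad \psi_k=\varphi_1\circ\dots\circ\varphi_k,\qquad \psi_0=\id,\qquad \eps_k=N_k\|\xi_k\|_\infty.
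$$
We denote by $\mathcal S\subset\Xi$ the set of sequences with finitely many non-zero terms.

\begin{Theorem}\label{thm:measure}
For $\xi\in\Xi$, the maps $\psi_k$ converge in $C^{\ell+1}$ to a diffeomorphism $\Psi(\xi)$. Set
$$
\pi(\xi)=\Psi(\xi)_\#\lambda,\qquad \m=\pi_\#\gamma.
$$
Then $\m$ has full support in $\PP$, and $\m$-almost every $\mu$ has a positive $C^\ell$ density.
\end{Theorem}

We first prove the estimate on which Part 1 rests. It says that composition with $\varphi_k$ and truncation at frequency $N_k$ have little effect on a map which lives at the previous scale.

\begin{Lemma}\label{lem:tame}
Let $\xi\in B_k$ and $\eps=N_k\|\xi\|_\infty$. Then $\|\xi\|_k\le C\eps$ and $[\xi]_k+[\varphi_\xi]_k+[\varphi_\xi^{-1}]_k\le C$. The derivatives of order $j\le s+1$ of $D(\varphi_\xi^{-1}\circ R)$ are bounded by $CN_k^j$. For every smooth $u:M\to\R^n$,
\begin{align}
|u\circ\varphi_\xi-u|_j&\le C\eps N_k^{j-1}[u]_k\qquad(0\le j\le s),\label{eq:tame1}\\
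\|u\circ\varphi_\xi-u\|_k+\|u-\Pi_ku\|_k&\le C(q_k^s+\eps)[u]_{k-1}.\label{eq:tame2}
\end{align}
\end{Lemma}

\begin{proof}
Bernstein's inequality gives $|\xi|_j\le CN_k^{j-1}\min(1,\eps)$ for $1\le j\le s+2$. The first assertions follow from the chain rule and the inverse function theorem.

With $\tilde u=u\circ R$, we have
$$
u\circ\varphi_\xi-u=\Big(\int_0^1D\tilde u(x+t\xi)\,dt\Big)\xi.
$$
For $j\le s$, the $C^j$ norm of the integral is at most $CN_k^j[u]_k$. This proves \eqref{eq:tame1}. At the top order, the usual estimate for a composition gives
$$
|u\circ\varphi_\xi|_{s+1}\le C\big(|u|_{s+1}+|u|_1|\xi|_{s+1}\big)\le C\big(|u|_{s+1}+\eps N_k^s[u]_k\big).
$$
Together with \eqref{eq:jackson}, this bounds the left side of \eqref{eq:tame2} by $C(N_k^{-s}|u|_{s+1}+\eps[u]_k)$. Finally, $N_k^{-s}|u|_{s+1}\le q_k^s[u]_{k-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
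By (R1), $[\psi_k]_k\le C^k$. Hence \eqref{eq:tame1} gives
$$
|\psi_k-\psi_{k-1}|_{\ell+1}\le C^kN_k^{\ell+1}\|\xi_k\|_\infty,
$$
which is summable on $\Xi$. Since $\sum\|\xi_k\|_{C^1}<\infty$, the inverses $\psi_k^{-1}$ are uniformly Lipschitz. The limit is therefore a $C^{\ell+1}$ diffeomorphism, and $\pi(\xi)$ has a positive $C^\ell$ density.

For the support, we use a factorization which will be needed again. Let $(G^\tau)_{\tau\in[0,1]}$ be a smooth isotopy with $G^0=\id$, and write
\begin{equation}\label{eq:factor}
G^1=(\id+u_1)\circ\dots\circ(\id+u_J),\qquad \id+u_j=(G^{(j-1)/J})^{-1}\circ G^{j/J}.
\end{equation}
For $J$ large, \eqref{eq:jackson} shows that $\Pi_ku_j\in B_k$ for all $j$ and $k$. As $k\to\infty$,
$$
\varphi_{\Pi_{k+1}u_1}\circ\dots\circ\varphi_{\Pi_{k+J}u_J}\longrightarrow G^1\quad\text{in }C^1.
$$
By (A), every smooth positive density is of the form $G^1_\#\lambda$. Thus $\pi(\mathcal S)$ is dense in $\PP$. Next, for $h\in V_1\times\dots\times V_K$,
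\begin{equation}\label{eq:lip}
\|\partial_h\psi_K\|_\infty\le\sum_{k\le K}2^k\|h_k\|_\infty.
\end{equation}
So $W_2(\pi(\xi),\pi(\xi'))\le\sum2^k\|\xi_k-\xi_k'\|_\infty$ on $\Xi$. For fixed $\xi'\in\mathcal S$, this sum is arbitrarily small with positive $\gamma$-probability, by \eqref{eq:moment} and independence.
\end{proof}

Let $\rho_K$ be the density of $(\psi_K^{-1}\circ\Psi)_\#\lambda$. It depends only on $(\xi_k)_{k>K}$. The Jacobian of $\varphi_k$ is $1+O(\|\xi_k\|_{C^1})$, so $\rho_K\to1$ uniformly on $M$, for each $\xi\in\Xi$. Since $\mu=\pi(\xi)=(\psi_K)_\#(\rho_K\lambda)$, a cylinder function $F$ satisfies
\begin{equation}\label{eq:chain}
\partial_h(F\circ\pi)=\int_M\nabla F(\mu)(\psi_K)\cdot\partial_h\psi_K\;\rho_K\,d\lambda,\qquad h\in V_1\times\dots\times V_K.
\end{equation}

\section{Integration by parts}

\begin{Theorem}\label{thm:ibp}
For every smooth vector field $v$ on $M$ there is $\beta_v\in L^2(\m)$, with $\|\beta_v\|_{L^2}\le C|v|_{s+1}$, such that for every cylinder function $F$,
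$$
\int_\PP\langle\nabla F(\mu),v\rangle_\mu\,\m(d\mu)=\int_\PP F\beta_v\,d\m.
$$
\end{Theorem}

\begin{proof}
We write the derivative along $v$ as a sum of derivatives in the variables $\xi_k$. Set $r_0=v$, and define $h_k\in V_k$ and tangent vector fields $r_k$ by
\begin{equation}\label{eq:rec}
h_k=\Pi_kr_{k-1},\qquad D\varphi_k\,r_k=r_{k-1}\circ\varphi_k-DR(x+\xi_k)h_k.
\end{equation}
Both $r_{k-1}$ and $h_k$ depend only on $\xi_1,\dots,\xi_{k-1}$.

Write $u=r_{k-1}$. Since $DR(x)u=u$, the right side of the second equation is
$$
(u\circ\varphi_k-u)+DR(x+\xi_k)(u-h_k)-\Big(\int_0^1D^2R(x+t\xi_k)\,dt\Big)(\xi_k,u).
$$
Lemma \ref{lem:tame}, (R2) and (R3) give
$$
\|r_k\|_k\le C(q_k^s+\eps_k)\|r_{k-1}\|_{k-1}.
$$
The variable $\eps_k$ is independent of $r_{k-1}$, and $\E\eps_k^2\le Cq_k^{2s}$ by \eqref{eq:moment}. By induction,
$$
(\E\|r_k\|_k^2)^{1/2}\le C^{k+1}N_k^{-s}|v|_{s+1}.
$$
Since $\|h_k\|_\infty\le CN_{k-1}^{-1}\|r_{k-1}\|_{k-1}$, we obtain from \eqref{eq:scales}
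\begin{equation}\label{eq:sumh}
\sum_kN_k^s\,(\E\|h_k\|_\infty^2)^{1/2}\le|v|_{s+1}\sum_kC^kq_k^{-s}N_{k-1}^{-1}\le C|v|_{s+1}.
\end{equation}

Now put $I_k=\int\nabla F(\mu)(\psi_k)\cdot D\psi_k\,r_k\,\rho_k\,d\lambda$, so that $I_0=\langle\nabla F(\mu),v\rangle_\mu$. We have $\rho_{k-1}\lambda=(\varphi_k)_\#(\rho_k\lambda)$. Equations \eqref{eq:chain} and \eqref{eq:rec} then give
$$
I_{k-1}=\partial_{h_k}(F\circ\pi)+I_k,
$$
where the derivative is taken in the variable $\xi_k$. Moreover $|I_k|\le C_F2^k|r_k|_0$, which tends to $0$ in $L^2(\gamma)$. Hence $\E I_0=\sum_k\E\,\partial_{h_k}(F\circ\pi)$.

The Lebesgue density $p_k$ of $\gamma_k$ is Lipschitz and vanishes outside $B_k$. Since $h_k$ does not depend on $\xi_k$, integration by parts in $V_k$ gives
$$
\E\,\partial_{h_k}(F\circ\pi)=-\E\big[(F\circ\pi)\,\partial_{h_k}\log p_k(\xi_k)\big].
$$
For fixed $h\in V_k$, the square in the definition of $\gamma_k$ yields
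$$
\int(\partial_h\log p_k)^2d\gamma_k\le C\big(N_k^{2s}\|h\|_{L^2}^2+\|h\|_{C^1}^2\big)\le CN_k^{2s}\|h\|_\infty^2.
$$
By \eqref{eq:sumh}, the series $-\sum_k\partial_{h_k}\log p_k(\xi_k)$ converges in $L^2(\gamma)$. Its conditional expectation given $\pi$ is the required $\beta_v$.
\end{proof}

\section{Quasi-invariance}

\begin{Theorem}\label{thm:qi}
If $g$ is a smooth diffeomorphism of $M$ isotopic to the identity, the image of $\m$ by $\mu\mapsto g_\#\mu$ is equivalent to $\m$.
\end{Theorem}

The proof uses a nonlinear version of \eqref{eq:rec}. It is close in spirit to a Nash--Moser scheme, with the factors $\varphi_k$ serving as successive corrections.

\begin{Lemma}\label{lem:step}
There are $c_0\in(0,1)$ and $k_0$ with the following property. Let $k\ge k_0$ and let $\xi\in V_k$ satisfy $N_k\|\xi\|_\infty\le q_k^s$. Let $\id+u$ be a smooth map from $M$ to $M$ with
\begin{equation}\label{eq:hyp}
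|u|_1\le c_0,\qquad [u]_{k-1}\le q_k^{-1}.
\end{equation}
Then $\xi$ and $\xi'=\xi+\Pi_ku$ belong to $B_k$, and $r=\varphi_{\xi'}^{-1}\circ(\id+u)\circ\varphi_\xi-\id$ satisfies
$$
\|r\|_k\le Cq_k^s[u]_{k-1}\le c_0.
$$
In particular, $r$ satisfies \eqref{eq:hyp} with $k+1$ in place of $k$.
\end{Lemma}

\begin{proof}
Write $h=\Pi_ku$. For $c_0$ small and $k_0$ large, \eqref{eq:bern} and \eqref{eq:jackson} show that $\xi$, $h$ and $\xi'$ belong to $B_k$, and all the points below lie in $\mathcal U$. Also $[u]_k\le|u|_1+q_k[u]_{k-1}\le2$.

Let $e=(\id+u)\circ\varphi_\xi-\varphi_{\xi'}$. Since $u=R(x+u)-R(x)$,
\begin{align*}
e=(u\circ\varphi_\xi-u)&+\big(R(x+\xi+u)-R(x+\xi+h)\big)\\
&-\big(R(x+\xi+u)-R(x+\xi)-R(x+u)+R(x)\big).
\end{align*}
By Taylor's formula and (R3), the last two brackets are $A(u-h)$ and $A'(\xi,u)$, where $A$ is a $k$-bounded field of linear maps and $A'$ a $k$-bounded field of bilinear maps. Lemma \ref{lem:tame} gives $\|e\|_k\le Cq_k^s[u]_{k-1}\le Cq_k^{s-1}$.

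With $\theta=\varphi_{\xi'}^{-1}\circ R$, we have $r=\big(\int_0^1D\theta(\varphi_{\xi'}+te)\,dt\big)e$. The integral is $k$-bounded by Lemma \ref{lem:tame} and (R3), so $\|r\|_k\le C\|e\|_k$. It remains to increase $k_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qi}]
Let $\Gamma$ be the law of $\Psi$ on the group of $C^1$ diffeomorphisms. For a smooth diffeomorphism $g$, set
$$
A_g=\{\Psi:\ |\Psi^{-1}\circ g\circ\Psi-\id|_1<c_0\}.
$$
We first show that the image of $\Gamma|_{A_g}$ by $\Psi\mapsto g\circ\Psi$ is absolutely continuous with respect to $\Gamma$.

Fix $K\ge k_0$ and let $r_K=\psi_K^{-1}\circ g\circ\psi_K-\id$. Let $\Xi_K$ be the set of $\xi\in\Xi$ such that $r_K$ satisfies \eqref{eq:hyp} with $k=K+1$, and $\eps_k\le q_k^s$ for all $k>K$. If $\xi\in\Xi$ and $\Psi(\xi)\in A_g$, then $\xi\in\Xi_K$ for $K$ large. Indeed, $r_K\to\Psi^{-1}\circ g\circ\Psi-\id$ in $C^1$. Applying (R1) $2K+1$ times gives $[r_K]_K\le C_gC^{2K}$, which is eventually at most $q_{K+1}^{-1}$. Finally, $\eps_k=o(N_k^{-1})$.

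On $\Xi_K$, apply Lemma \ref{lem:step} successively for $k>K$, with $u=r_{k-1}$. This defines $h_k=\Pi_kr_{k-1}$ and $r_k$. Put $h_k=0$ for $k\le K$, and $\xi'=\xi+h$. By induction,
$$
g\circ\psi_k(\xi)=\psi_k(\xi')\circ(\id+r_k),\qquad \|r_k\|_k\le C_KC^kN_k^{-s}\qquad(k>K).
$$
As in \eqref{eq:sumh}, the sum $\sum N_k^s\|h_k\|_\infty$ is bounded by a constant depending only on $K$. Hence $\xi'\in\Xi$ and $g\circ\Psi(\xi)=\Psi(\xi')$.

Extend the definition of $h$ to all sequences as follows. Set $h_k=0$ if some $\xi_j$ with $j\le K$ is outside $B_j$, if $r_K$ fails \eqref{eq:hyp}, or if $\eps_j>q_j^s$ for some $K<j<k$. Then $h_k$ depends only on $\xi_1,\dots,\xi_{k-1}$, and the bound on the sum persists. By (D), the image of $\gamma^0$ by $\xi\mapsto\xi+h$ is absolutely continuous with respect to $\gamma^0$. Since $\gamma$ and $\gamma^0$ are equivalent on $\Xi$, every $\Gamma$-null set $A$ satisfies $\gamma(\Xi_K\cap\{g\circ\Psi\in A\})=0$. Taking the union over $K$ proves the claim.

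Now let $(g^t)$ be a smooth isotopy from $\id$ to $g$. Let $\Omega_J$ be the set of $\Psi$ such that
$$
g^{(j-1)/J}\circ\Psi\in A_{g^{j/J}\circ(g^{(j-1)/J})^{-1}}\qquad(1\le j\le J).
$$
Applying the claim $J$ times, the image of $\Gamma|_{\Omega_J}$ by $g$ is absolutely continuous with respect to $\Gamma$. By uniform continuity, every $\Psi$ belongs to some $\Omega_J$. So the image of $\Gamma$ by $g$ is absolutely continuous with respect to $\Gamma$. The same holds for $g^{-1}$, and we conclude by pushing forward to $\PP$.
\end{proof}

\part{The diffusion}

\section{The Dirichlet form}

Let $\mathcal H$ be the Hilbert space of maps $(\mu,x)\mapsto X(\mu)(x)\in T_xM$ which are square integrable for $\m(d\mu)\mu(dx)$.

\begin{Theorem}\label{thm:form}
The gradient, defined on cylinder functions, is closable from $L^2(\m)$ to $\mathcal H$. Let $\DD$ be the domain of its closure. Then $\EE(F)=\|\nabla F\|_{\mathcal H}^2$ is a regular, strongly local and conservative Dirichlet form with domain $\DD$. Its generator acts on cylinder functions by
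$$
LF=\sum_{i,j}\partial_{ij}\Phi\,\langle\nabla f_i,\nabla f_j\rangle_\mu-\sum_i\partial_i\Phi\,\beta_{\nabla f_i}.
$$
It is associated with an $\m$-reversible diffusion $(\mu_t)$ on $\PP$. When $\mu_0$ has law $\m$ and $f$ is smooth, the process $\langle f,\mu_t\rangle+\int_0^t\beta_{\nabla f}(\mu_\tau)\,d\tau$ is a continuous martingale with quadratic variation $2\int_0^t\|\nabla f\|_{\mu_\tau}^2d\tau$.
\end{Theorem}

\begin{proof}
For cylinder functions $F,G$, Theorem \ref{thm:ibp} applied to $FG$ gives
$$
\int G\,\langle\nabla F,v\rangle_\mu\,d\m=\int F\,\big(G\beta_v-\langle\nabla G,v\rangle_\mu\big)\,d\m.
$$
The fields $G(\mu)v(x)$ span a dense subspace of $\mathcal H$. The adjoint of $\nabla$ is thus densely defined, and $\nabla$ is closable. The same identity, with $G=\partial_i\Phi$ and $v=\nabla f_i$, gives the formula for $L$.

The Markov property and strong locality follow from the chain rule. Cylinder functions contain the constants and are dense in $C(\PP)$, so the form is conservative and regular. The remaining statements are the general theory of such forms \cite[Chapters 5 and 7]{FOT}.
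\end{proof}

In other words, $(\mu_t)$ solves a Dean--Kawasaki equation with the noise $\mathrm{div}(\sqrt{2\mu_t}\,dW_t)$, where $W$ is a cylindrical Wiener process, and with a singular drift. We write $P_t=e^{tL}$.

\section{Functional inequalities}

\begin{Theorem}\label{thm:lsi}
For all $F\in\DD$, $\Ent_\m(F^2)\le C\EE(F)$. For all $t>0$, the operator $P_t$ has a kernel with respect to $\m$, bounded by $\exp(Ct^{-2})$. In particular, $L$ has discrete spectrum and a spectral gap.
\end{Theorem}

\begin{proof}
Let $F$ be a cylinder function. By \eqref{eq:bern}, \eqref{eq:lip} and \eqref{eq:chain}, the gradient of $F\circ\pi$ in the Euclidean variable $\xi_k$ has norm at most $L_k\|\nabla F(\mu)\|_\mu$, where $L_k=2^k(2N_k+1)^{n/2}$. We have
$$
L_k^2\le CN_k^{n+1},\qquad N_k^{-2s}L_k^2\le CN_k^{-n-7}.
$$
Both inequalities in (C) apply to $\gamma_k$, with $a=N_k^{-s}$. Use the second for $k\le K$ and the first for $k>K$. Subadditivity of entropy over the product gives
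$$
\Ent_\m(F^2)\le\Big(\tau\sum_{k\le K}L_k^2+CN_{K+1}^{-n-7}\Big)\EE(F)+\frac K\tau\int F^2d\m.
$$
The choice $K=0$ is the logarithmic Sobolev inequality.

Given $\delta>0$, take the least $K$ with $CN_{K+1}^{-n-7}\le\delta/2$. If $K\ge1$, then $N_K^{n+7}\le C/\delta$, and we choose $\tau=\delta/(2\sum_{k\le K}L_k^2)$. Then $K/\tau\le CN_K^{n+2}/\delta\le C\delta^{-2}$. So, for every $\delta>0$,
$$
\Ent_\m(F^2)\le\delta\,\EE(F)+C\delta^{-2}\int F^2d\m.
$$
These inequalities extend to $\DD$ by density. For a symmetric Markov semigroup, the last family of inequalities implies $\|P_t\|_{L^2\to L^\infty}\le\exp(Ct^{-2})$; see \cite[Theorem 2.2.7 and Example 2.3.4]{Dav}. The kernel bound follows by duality and the semigroup property, and it makes $P_t$ a Hilbert--Schmidt operator.
\end{proof}

\section{The intrinsic distance}

We now show that the energy determines the metric.

\begin{Theorem}\label{thm:stol}
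For $F\in L^2(\m)$, the following are equivalent.
\begin{enumerate}
\item[(i)] $F\in\DD$ and $\|\nabla F(\mu)\|_\mu\le1$ for $\m$-almost every $\mu$.
\item[(ii)] $F$ coincides $\m$-almost everywhere with a $1$-Lipschitz function on $(\PP,W_2)$.
\end{enumerate}
\end{Theorem}

The implication from (ii) to (i) is in the appendix. For the converse, the difficulty is that very different parameters $\xi$ can give nearby measures. The next lemma joins them by a path along which the measure moves very little.

\begin{Lemma}\label{lem:lift}
Let $\xi^0,\xi^1\in\mathcal S$ and $\delta>0$. There are a smooth path $(\zeta^t)_{t\in[0,1]}$ from $\xi^0$ to $\xi^1$ in some finite product $B_1\times\dots\times B_K$, and a smooth family $(z^t)$ of divergence-free vector fields, such that $\Psi^t=\Psi(\zeta^t)$ satisfies
$$
\int_0^1\|\partial_t\Psi^t-D\Psi^tz^t\|_{L^2(\lambda)}\,dt\le W_2(\pi(\xi^0),\pi(\xi^1))+\delta.
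$$
\end{Lemma}

\begin{proof}
Let $\xi^t=(1-t)\xi^0+t\xi^1$, $\psi^t=\Psi(\xi^t)$ and $\mu^t=\psi^t_\#\lambda$. By (B), choose $(\nu^t,w^t)$ joining $\mu^0$ to $\mu^1$ with
$$
\int_0^1\|w^t\|_{\nu^t}dt\le W_2(\mu^0,\mu^1)+\delta/2.
$$
Let $(H^{t,\tau})_\tau$ be the flow given by (A) from $\mu^t$ to $\nu^t$, and set
$$
G^{t,\tau}=(\psi^t)^{-1}\circ H^{t,\tau}\circ\psi^t,\qquad \chi^t=\psi^t\circ G^{t,1}.
$$
Then $\chi^t_\#\lambda=\nu^t$, and $G^{t,\tau}=\id$ for $t\in\{0,1\}$.

Define $z^t$ by $\partial_t\chi^t-D\chi^tz^t=w^t\circ\chi^t$. Differentiating $\int f\circ\chi^t\,d\lambda=\int f\,d\nu^t$ gives $\int\nabla(f\circ\chi^t)\cdot z^t\,d\lambda=0$ for all smooth $f$. So $z^t$ is divergence-free.

Factor $G^{t,1}$ as in \eqref{eq:factor}, with $J$ independent of $t$. The maps $u_j^t$ are smooth in $(t,x)$ and vanish for $t\in\{0,1\}$. For $k$ large, let $\zeta^t$ consist of the first $k$ terms of $\xi^t$, followed by $\Pi_{k+1}u_1^t,\dots,\Pi_{k+J}u_J^t$. This path joins $\xi^0$ to $\xi^1$. As $k\to\infty$, $\Psi(\zeta^t)\to\chi^t$ in $C^1([0,1]\times M)$. The integral in the statement therefore tends to $\int_0^1\|w^t\|_{\nu^t}dt$.
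\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stol}, (i) implies (ii)]
Let $F_K=\E[F\circ\pi\,|\,\xi_1,\dots,\xi_K]$, a function on $B_1\times\dots\times B_K$.

Fix $h\in V_1\times\dots\times V_K$ and a smooth divergence-free field $z$. For a cylinder function $G$, the field $\nabla G(\mu)$ is a gradient, so $\int\nabla G(\mu)(\psi_K)\cdot D\psi_Kz\,d\lambda=0$. We may subtract this from \eqref{eq:chain}. The Cauchy--Schwarz inequality then gives $|\partial_h(G\circ\pi)|\le\|\nabla G(\mu)\|_\mu\Lambda_K$, where
$$
\Lambda_K=\min\Big\{\|\partial_h\psi_K\|_\infty,\ \|\partial_h\psi_K-\rho_K^{-1}D\psi_Kz\|_{L^2(\rho_K\lambda)}\Big\}.
$$
Take conditional expectations, and let $G$ tend to $F$ in $\DD$. The density of $\gamma_1\otimes\dots\otimes\gamma_K$ is locally bounded below, and $\Lambda_K$ is bounded. We obtain, in the sense of distributions,
\begin{equation}\label{eq:dist}
|\partial_hF_K|\le\E[\Lambda_K\,|\,\xi_1,\dots,\xi_K].
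\end{equation}

By \eqref{eq:lip}, $F_K$ has a version which is $1$-Lipschitz for the distance $\sum2^k\|\xi_k-\xi_k'\|_\infty$. We use this version. The right side of \eqref{eq:dist} is continuous in $(\xi_1,\dots,\xi_K)$. Thus \eqref{eq:dist} holds at every point, for the upper limit of the absolute difference quotients in the direction $h$.

Since $F_K$ is the average of $F_{K+1}$ in its last variable,
$$
|F_{K+1}(\xi_1,\dots,\xi_K,0)-F_K(\xi_1,\dots,\xi_K)|\le2^{K+1}\E\|\xi_{K+1}\|_\infty.
$$
The right side is summable. So $\hat F(\xi)=\lim_KF_K(\xi_1,\dots,\xi_K)$ exists for $\xi\in\mathcal S$, and
\begin{equation}\label{eq:unif}
\sup_{B_1\times\dots\times B_K}|\hat F-F_K|\longrightarrow0.
\end{equation}

Let $\xi^0,\xi^1\in\mathcal S$, and take $(\zeta^t,z^t)$ from Lemma \ref{lem:lift}. For every large $K$, we view $\zeta^t$ as a path in $B_1\times\dots\times B_K$, along which $\psi_K=\Psi^t$. By \eqref{eq:dist},
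$$
|F_K(\xi^1)-F_K(\xi^0)|\le\int_0^1\E\min\Big\{\|\partial_t\Psi^t\|_\infty,\ \|\partial_t\Psi^t-\rho_K^{-1}D\Psi^tz^t\|_{L^2(\rho_K\lambda)}\Big\}\,dt.
$$
Only $\rho_K$ is random here, and $\rho_K\to1$ uniformly on $M$, almost surely. Let $K\to\infty$ by bounded convergence, and then let $\delta\to0$. This gives
$$
|\hat F(\xi^1)-\hat F(\xi^0)|\le W_2(\pi(\xi^1),\pi(\xi^0)).
$$
Since $\pi(\mathcal S)$ is dense, $\hat F=\bar F\circ\pi$ for a $1$-Lipschitz function $\bar F$ on $\PP$. Finally, martingale convergence and \eqref{eq:unif} give, $\gamma$-almost surely,
$$
F(\pi(\xi))=\lim_KF_K(\xi_1,\dots,\xi_K)=\lim_K\bar F\big((\psi_K)_\#\lambda\big)=\bar F(\pi(\xi)).\qedhere
$$
\end{proof}

\begin{Theorem}\label{thm:varadhan}
For non-empty open sets $A,B\subset\PP$,
$$
\lim_{t\to0}4t\log\int_AP_t\mathbf 1_B\,d\m=-\inf_{\mu\in A,\ \nu\in B}W_2^2(\mu,\nu).
$$
\end{Theorem}

\begin{proof}
The theorem of Hino and Ram\'irez \cite{HR} applies to any local conservative Dirichlet form on a probability space, and to any sets of positive measure. In our normalization, it says that the limit is $-d(A,B)^2$, where
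$$
d(A,B)=\sup\Big\{\operatorname*{ess\,inf}_BF-\operatorname*{ess\,sup}_AF:\ F\in\DD\cap L^\infty,\ \|\nabla F(\mu)\|_\mu\le1\ \text{a.e.}\Big\}.
$$
By Theorem \ref{thm:stol}, the supremum runs over the $1$-Lipschitz functions. Since $\m$ has full support, their essential bounds on open sets are true bounds. Hence $d(A,B)=\inf_{A\times B}W_2$, the supremum being attained by the distance to $A$.
\end{proof}

\section{Extensions}

\subsection*{Gibbs measures}
If $V$ is Lipschitz on $\PP$, all the results hold for the probability measure proportional to $e^{-V}\m$, with constants depending on $V$. Indeed, $V\in\DD$ by Theorem \ref{thm:stol}, so $\beta_v$ is replaced by $\beta_v+\langle\nabla V,v\rangle_\mu$. The domain $\DD$ and the null sets are unchanged. Entropies and energies change by bounded factors.

\subsection*{Open questions}
The measure $\m$ is not canonical, since it depends on the embedding and on the scales. We do not treat non-compact manifolds, and we claim no lower Ricci bound; such bounds fail for the entropic measure on the interval \cite{Cho}. We do not know whether the heat kernel has a continuous version. If it did, $P_t$ would map bounded functions to continuous ones. In dimension one, a smoothing effect of this kind holds for a different process, due to Delarue and Hammersley \cite{DH}.

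\appendix
\section{Standard proofs}

\begin{proof}[Proof of Theorem \ref{thm:stol}, (ii) implies (i)]
The argument follows \cite{DS1,FSS}. We use two standard properties of $\DD$.
\begin{itemize}
\item It is stable under finite maxima and minima. Almost everywhere, the gradient is that of a function attaining the extremum.
\item If $F_j\to F$ in $L^2$, $\|\nabla F_j(\mu)\|_\mu\le g_j(\mu)$ and $g_j\to g$ boundedly, then $F\in\DD$ and $\|\nabla F(\mu)\|_\mu\le g(\mu)$. This follows from weak compactness and Mazur's lemma.
\end{itemize}
Since $\m$-almost every $\mu$ has a density, mollification shows that $\langle f,\cdot\rangle\in\DD$, with gradient $\nabla f$, for every Lipschitz function $f$ on $M$.

Fix $\nu\in\PP$ and consider the cost $c=d_M^2/2$. The $c$-concave functions vanishing at a fixed point form a compact subset of $C(M)$. They are uniformly Lipschitz and uniformly semiconcave. Let $(f_i)$ be dense in this set. By Kantorovich duality,
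$$
F_j(\mu)=\max_{i\le j}\big(\langle f_i,\mu\rangle+\langle f_i^c,\nu\rangle\big)\nearrow\tfrac12W_2^2(\mu,\nu).
$$
For almost every $\mu$, $\nabla F_j(\mu)=\nabla f_{i(j)}$ for a maximizing index $i(j)$. Every uniform limit $f$ of a subsequence of $(f_{i(j)})$ is an optimal potential for $(\mu,\nu)$. By semiconcavity, the gradients converge almost everywhere along that subsequence. As $\mu$ has a density, McCann's theorem \cite{McC} gives $\|\nabla f\|_\mu=W_2(\mu,\nu)$. Hence $\|\nabla F_j(\mu)\|_\mu\to W_2(\mu,\nu)$ boundedly.

It follows that $\frac12W_2^2(\cdot,\nu)\in\DD$, with gradient of norm at most $W_2(\cdot,\nu)$. Apply the chain rule to $(W_2^2(\cdot,\nu)+\delta)^{1/2}$ and let $\delta\to0$. This shows that $W_2(\cdot,\nu)$ satisfies (i). Finally, a $1$-Lipschitz function $F$ is the decreasing limit of $\min_{i\le j}(F(\nu_i)+W_2(\cdot,\nu_i))$, where $(\nu_i)$ is dense in $\PP$. So $F$ satisfies (i).
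\end{proof}

\end{document}
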